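\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\diam}{\operatorname{diam}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
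\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Furstenberg sets for higher order transversal families]{Furstenberg set theorem for cinematic and higher order transversal families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $(s,t)$-Furstenberg sets for families of graphs with $k$ degrees of freedom have dimension at least $\min\{s+t,((2k-1)s+t)/k,s+1\}$. The case $k=2$ is the theorem of Orponen, Py\"or\"al\"a and Yi, with less smoothness. The case $k=3$ gives the circular Furstenberg conjecture of Green, Harris, Ou, Ren and Tammen. For $s\geq 3/4$ we prove the sharp bound $\min\{s+t,(3s+t)/2,s+1\}$ for every $k$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper extends the Furstenberg set theorem to families of plane curves which may be tangent to each other. Let $I\subset\R$ be a compact interval, and let $\cF$ be a non-empty family of functions on $I$, equipped with a metric. Let $s\in(0,1]$ and $t\geq 0$. We call $F\subset\R^2$ an \emph{$(s,t)$-Furstenberg set for $\cF$} if $\Hd\cF\geq t$ and $\Hd(F\cap\Gamma_f)\geq s$ for all $f\in\cF$, where $\Gamma_f$ is the graph of $f$. Our starting point is the main result of \cite{OPY}.

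\begin{thm}[Orponen--Py\"or\"al\"a--Yi]\label{t:OPY}
Assume that $\cF\subset C^2(I)$ and $\mathfrak T\geq 1$ satisfy
\[ |f(x)-g(x)|+|f'(x)-g'(x)|\geq \mathfrak T^{-1}\|f-g\|_{C^2(I)},\qquad f,g\in\cF,\ x\in I. \]
Then every $(s,t)$-Furstenberg set for $\cF$ has dimension at least $\min\{s+t,\frac{3s+t}{2},s+1\}$.
\end{thm}

For lines this is the theorem of Ren and Wang \cite{RW}, which builds on work of Orponen and Shmerkin \cite{OS}. The hypothesis excludes tangencies, and \cite{OPY} asks what remains true for the \emph{cinematic} families of Pramanik, Yang and Zahl \cite{PYZ}, such as circles. We allow tangencies of any fixed order.

\begin{definition}[$k$-transversal family]\label{d:trans}
Let $k\geq 2$ and $\alpha\in(0,1]$. Write
\[ \|u\|:=\max_{0\leq j<k}\|u^{(j)}\|_{L^\infty(I)}+[u']_\alpha, \]
where $[\,\cdot\,]_\alpha$ is the H\"older seminorm. A family $\cF\subset C^{k-1}(I)$ of functions with finite norm is \emph{$k$-transversal with constant $\mathfrak T$} if
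\begin{equation}\label{e:trans}
\max_{0\leq j<k}|f^{(j)}(x)-g^{(j)}(x)|\geq\mathfrak T^{-1}\|f-g\|,\qquad f,g\in\cF,\ x\in I.
\end{equation}
It is \emph{strongly $k$-transversal} if \eqref{e:trans} remains true after adding $[f^{(k-1)}-g^{(k-1)}]_\alpha$ to $\|f-g\|$. The metric on $\cF$ is $\|f-g\|$.
\end{definition}

\begin{remark}
For $k=2$ the two notions coincide, and they weaken the hypothesis of Theorem \ref{t:OPY} from $C^2$ to $C^{1,\alpha}$. For $k\geq3$ the norm $\|\cdot\|$ is comparable to the $C^{k-1}$-norm. In particular, all cinematic families in the sense of \cite{PYZ} are $3$-transversal.
\end{remark}

\begin{ex}\label{ex:smooth}
Let $g(z,x)$ be smooth, with $z\in\R^k$. Suppose that $z\mapsto(\partial_x^jg(z,x))_{0\leq j<k}$ has invertible differential at $z_0$ for every $x\in I$. If $B$ is a small ball centred at $z_0$, then $\{g(z,\cdot):z\in B\}$ is strongly $k$-transversal, and its metric is comparable to $|z-z'|$. This covers polynomials of degree less than $k$. With $k=3$ it covers the sine waves $z_1\cos x+z_2\sin x+z_3$. It also covers circular arcs, because the centre and radius are smooth functions of the $2$-jet.
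\end{ex}

The main result is the following.

\begin{thm}\label{t:main}
Let $k\geq2$, $s\in(0,1]$ and $t\in[0,k]$. Let $F$ be an $(s,t)$-Furstenberg set for a $k$-transversal family. Then
\begin{equation}\label{e:main1}
\Hd F\geq\min\Big\{s+t,\ \frac{(2k-1)s+t}{k},\ s+1\Big\}.
\end{equation}
If $s\geq 3/4$, then, regardless of $k$,
\begin{equation}\label{e:main2}
\Hd F\geq\min\Big\{s+t,\ \frac{3s+t}{2},\ s+1\Big\}.
\end{equation}
\end{thm}

The middle term in \eqref{e:main1} corresponds to the Pach--Sharir incidence bound \cite{PS} for curves with $k$ degrees of freedom. The bound \eqref{e:main2} is sharp, since it is already sharp for lines.

\begin{cor}\label{c:circles}
Let $s\in(0,1]$ and $t\in[0,3]$. Suppose that $F\subset\R^2$ meets every circle from a non-empty $t$-dimensional family in a set of dimension at least $s$. Then
\[ \Hd F\geq\min\{s+t,\tfrac{5s+t}{3},s+1\}, \]
and \eqref{e:main2} holds if $s\geq3/4$.
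\end{cor}

The first assertion is the \emph{circular Furstenberg conjecture} of Green, Harris, Ou, Ren and Tammen \cite{GHORT}; see also \cite[Section 1.2]{Xie}. The second is strictly stronger than the conjecture for $s<t<3-2s$. It is sharp, as one sees by applying an inversion to the linear examples.

\begin{remark}[Earlier work]
The case $s=1$ of Corollary \ref{c:circles} goes back to Wolff \cite{Wolff}, and Liu \cite{Liu} proved the bound $s+t/3$. The range $t\leq s$ is due to F\"assler, Liu and Orponen \cite{FLO}. Zahl \cite{Zahl} extended it to smooth families with tangencies of bounded order. Following partial results in \cite{GHORT}, and a projection theorem of Gan, Guth and Maldague \cite{GGM}, Xie \cite{Xie} recently settled the range $2s+t\geq3$ for circles and smooth cinematic families. To our knowledge the conjecture was open in the remaining range $s<t<3-2s$.

In other directions, O'Regan, Wu and Yi \cite{OWY} proved a two-ends version of Theorem \ref{t:OPY}. The papers \cite{OSspread,CSWZ} give optimal estimates for lines and planes under additional local non-concentration hypotheses.
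\end{remark}

For $k\geq3$ and $s<3/4$, we do not claim that the middle term in \eqref{e:main1} is optimal. Write
\[ p_k(s,t):=\min\Big\{t,\frac{t+(k-1)s}{k},1\Big\},\qquad q_k(s,t):=\min\Big\{1,\ \min_{1\leq j\leq k}\Big(\frac tj+\frac{(j-1)s}{2}\Big)\Big\}. \]
Theorem \ref{t:main} gives the lower bound $s+p_k$, whereas the grid construction in Example \ref{ex:grid} has size $s+q_k$. We reach the larger exponent under a regularity hypothesis.

\begin{thm}\label{t:regular}
Let $F$ be an $(s,t)$-Furstenberg set for a strongly $k$-transversal family $\cF$. Assume either that $\cF$ has packing dimension $t$, or that each $F\cap\Gamma_f$ has a subset whose Hausdorff and packing dimensions both equal $s$. Then $\Hd F\geq s+q_k(s,t)$.
\end{thm}

\subsection{Proof outline and structure of the paper}
The only deep input is the theorem of Ren and Wang for straight lines. We do not use Theorem \ref{t:OPY}, a high-low lemma, or decoupling.

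Choose a random curve $f$ and a random marked point $x$ on it. In Section \ref{s:branching} we study the entropy of the jet $(f(x),\ldots,f^{(k-1)}(x))$, with a separate resolution for each coordinate. An arc of length $\delta^a$ and thickness $\delta^c$ determines $f^{(j)}$ up to $\delta^{c-ja}$. At almost every $(c,a)$ the entropy has a derivative $d_j(c,a)\in[0,1]$ with respect to the $j$th resolution. Locally the graphs of $f^{(j)}$ look like lines with slope $f^{(j+1)}$, so the Ren--Wang theorem gives inequalities between $d_j$ and $d_{j+1}$. These are proved in Section \ref{s:local}.

The remaining task is to integrate the local inequalities. In Section \ref{s:particles} we regard $c$ as position and $a$ as time. Submodularity of entropy then says that $d_j$ is the density of particles with speed $j$, in a system where particles can only slow down. The size of the Furstenberg set is bounded below in terms of the mass of particles which stop in $[0,1]$. We estimate this mass in Sections \ref{s:general} and \ref{s:regular}.

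Several ingredients have precedents. Branching functions and local linearisation are used in \cite{OS,RW,OPY}, and multi-parameter branching functions on phase space appear in the work of Cohen, Pohoata and Zakharov \cite{CPZ}. Proposition \ref{p:particles} is a variant of the superposition principle for continuity equations \cite[Chapter 8]{AGS}. The decomposition in Section \ref{s:general} is modelled on the arguments of Besicovitch and Erd\H{o}s for the density of sumsets (see \cite[Chapter I]{HR}). Its intervals play the role of the semi-well spaced scales in \cite{RW}.

\subsection{A discretised version}
The terminology below is explained in Section \ref{s:prelim}.

\begin{thm}\label{t:discrete}
Fix $k,\alpha,\mathfrak T$, and let $s\in(0,1]$, $t\in(0,k]$ and $\eta>0$. There exist $\epsilon,\delta_0>0$ such that the following holds for all $\delta\in2^{-\N}\cap(0,\delta_0]$.

Let $\cF$ be a $k$-transversal family on $[0,1]$ with constant $\mathfrak T$. Assume that $\cF$ is a $(\delta,t,\delta^{-\epsilon})$-set, and that $\|f\|\leq1$ for $f\in\cF$. For each $f\in\cF$, let $E_f\subset\delta\Z\cap[0,1)$ be a $(\delta,s,\delta^{-\epsilon})$-set with $|E_f|\geq M$. Then
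\begin{equation}\label{e:discrete}
|\{(x,f(x)):f\in\cF,\ x\in E_f\}|_\delta\geq\delta^{\eta-p}M
\end{equation}
in each of the following cases:
\begin{enumerate}
\item[(i)] $p=p_k(s,t)$;
\item[(ii)] $p=p_2(s,t)$ and $s\geq3/4$;
\item[(iii)] $p=q_k(s,t)$, the family is strongly $k$-transversal with constant $\mathfrak T$, and either $|\cF|_r\leq\delta^{-\epsilon}r^{-t}$ for all $r\in[\delta,1]$, or $|E_f|_r\leq\delta^{-\epsilon}r^{-s}$ for all $f\in\cF$ and $r\in[\delta,1]$.
\end{enumerate}
\end{thm}

\begin{ex}\label{ex:grid}
Let $s,p\in(0,1]$ be such that $\delta^s,\delta^p\in2^{-\N}$. Take $E_f=\delta^s\Z\cap[0,1)$, and let $\cF$ consist of the polynomials $\sum_{j<k}a_jx^j$ with $a_j\in\delta^{p-js}\Z\cap[0,1)$. Up to constant rescaling, $\cF$ is a $(\delta,t,O(1))$-set with $t=\sum_{j<k}(p-js)_+$. For this $t$ we have $q_k(s,t)=p$. All the values $f(x)$, $x\in E_f$, lie in $\delta^p\Z$. So, for general configurations, \eqref{e:discrete} cannot hold with an exponent above $q_k$. In particular, for $k\geq 3$ the threshold $3/4$ in (ii) cannot be lowered below $1/2$.
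\end{ex}

\subsection{From Theorem \ref{t:discrete} to the dimension estimates}
The deduction is standard; compare \cite[Section 1.3]{OPY}. We may assume that $t>0$ and $I=[0,1]$. By \eqref{e:trans}, the map $f\mapsto(f^{(j)}(0))_{j<k}$ is a bi-Lipschitz embedding of $\cF$ in $\R^k$. Fix $\eta>0$, and let $\epsilon<\min\{s,t,\eta\}$ be as in Theorem \ref{t:discrete}. Put $s'=s-\epsilon/2$, $t'=t-\epsilon/2$ and $A_f=\{x:(x,f(x))\in F\}$.

By countable stability of dimension, we may pass to a bounded subfamily with $\mathcal H^{t'}_\infty(\cF)>0$ and $\inf_f\mathcal H^{s'}_\infty(A_f)>0$. A vertical dilation gives $\|f\|\leq1$ without changing $\mathfrak T$. In the setting of Theorem \ref{t:regular}, the definition of packing dimension also lets us arrange that $|\cF|_r\leq Cr^{-t-\epsilon/2}$ for $r\leq 1$, or, after shrinking $A_f$, that $|A_f|_r\leq Cr^{-s-\epsilon/2}$ with $C$ independent of $f$.

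Cover $F$ by sufficiently small dyadic squares, and let $\cP_m$ be those with side $2^{-m}$. Pigeonholing twice, we find a large $m$ and a subfamily of $\mathcal H^{t'}_\infty$-content at least $m^{-2}$, all of whose members satisfy
\[ \mathcal H^{s'}_\infty(\{x\in A_f:(x,f(x))\in\cup\cP_m\})\geq m^{-2}. \]
Set $\delta=2^{-m}$. We use the discrete Frostman lemma \cite[Lemma 3.13]{FaO}: a set in the unit ball of $\R^d$ with $\mathcal H^u_\infty$-content $\kappa>0$ contains a $(\delta,u,O(\kappa^{-1}))$-set. It yields a $(\delta,t,\delta^{-\epsilon})$-subset of $\cF$. It also yields $(\delta,s,\delta^{-\epsilon})$-sets $E_f\subset\delta\Z\cap[0,1)$ such that each point $(x,f(x))$, $x\in E_f$, lies within $O(\delta)$ of $\cup\cP_m$. Since $|E_f|\geq\delta^{\epsilon-s}$, Theorem \ref{t:discrete} gives $|\cP_m|\gtrsim\delta^{2\eta-s-p}$. Hence $\Hd F\geq s+p-2\eta$. This proves Theorems \ref{t:main} and \ref{t:regular}.

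For Corollary \ref{c:circles}, divide each circle into eight equal arcs according to the direction of the normal. One of them meets $F$ in dimension at least $s$, and the same choice works for a $t$-dimensional subfamily. Rotate the plane so that these arcs are graphs. Then restrict the centres and radii to a small ball, at an arbitrarily small loss in $t$, and apply Example \ref{ex:smooth} and Theorem \ref{t:main}.

\section{Preliminaries}\label{s:prelim}

\subsection*{Notation and terminology}
We write $|P|$ for cardinality and $|P|_r$ for the $r$-covering number. A \emph{$(\delta,s,C)$-set} is a non-empty finite $\delta$-separated set $P$ such that $|P\cap B(x,r)|\leq Cr^s|P|$ for all $x$ and all $r\in[\delta,1]$. Implicit constants may depend on $k,\alpha,\mathfrak T$. Powers $\delta^c$, $c\in\R$, are rounded to a power of $2$, monotonically in $c$. We write $\lfloor y\rfloor_c$ for the left endpoint of the dyadic interval of length $\delta^c$ containing $y$.

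\subsection{Planar estimates}
The next statement is \cite[Theorem 4.1]{RW} after point-line duality.

\begin{thm}[Ren--Wang]\label{t:RW}
Let $\varsigma\in(0,1]$, $\tau\in(0,2]$, $C\geq1$ and $\eta>0$. The following holds for some $\epsilon>0$ and all sufficiently small $\rho\in2^{-\N}$. Let $\cL\subset[-C,C]^2$ be a $(\rho,\tau,\rho^{-\epsilon})$-set. For $\lambda\in\cL$, let $E_\lambda\subset[0,1]$ be a $(\rho,\varsigma,\rho^{-\epsilon})$-set with $|E_\lambda|\geq M$. Then
\[ |\{(\xi,\lambda_1+\lambda_2\xi):\lambda\in\cL,\ \xi\in E_\lambda\}|_\rho\geq\rho^{\eta-p_2(\varsigma,\tau)}M. \]
\end{thm}

We also need two classical bounds which require no smoothness.

\begin{lemma}\label{l:elementary}
Let $0<\epsilon\leq\varsigma/2$, and let $\cL,E_\lambda$ be as above, with $E_\lambda\subset\rho\Z$ and $M\leq|E_\lambda|\leq\rho^{-\epsilon}M$. Let $U_\lambda\colon[0,1]\to\R$ be functions satisfying
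\begin{equation}\label{e:diam}
\diam\{\xi:|U_\lambda(\xi)-U_{\lambda'}(\xi)|\leq\rho\}\leq C\rho/|\lambda-\lambda'|,\qquad\lambda\neq\lambda'.
\end{equation}
If $\rho$ is small, the family $\cP$ of dyadic $\rho$-squares containing the points $(\xi,U_\lambda(\xi))$, $\xi\in E_\lambda$, satisfies
\[ |\cP|\geq\rho^{O(\epsilon/\varsigma)}\max\{\rho^{-\min\{\varsigma,\tau\}},\rho^{-\tau/2}\}M. \]
\end{lemma}

\begin{proof}
Let $\cP_\lambda$ be the squares contributed by $\lambda$. If $|\lambda-\lambda'|+\rho\sim r$, then \eqref{e:diam} gives $|\cP_\lambda\cap\cP_{\lambda'}|\lesssim_C\rho^{-2\epsilon}(\rho/r)^\varsigma M$. By Cauchy--Schwarz, summing over dyadic $\rho\leq r\lesssim_C1$,
\[ (M|\cL|)^2\leq|\cP|\sum_{\lambda,\lambda'}|\cP_\lambda\cap\cP_{\lambda'}|\lesssim_C|\cP||\cL|^2M\rho^{-3\epsilon}\sum_r r^\tau(\rho/r)^\varsigma. \]
This gives the first bound. Next let $r_0=\rho^{2\epsilon/\varsigma}$. At least half of the pairs in $E_\lambda\times E_\lambda$ are $r_0$-separated. By \eqref{e:diam}, two squares with $r_0$-separated first coordinates belong to $\lesssim_Cr_0^{-2}$ common families $\cP_\lambda$. Thus $|\cP|^2\gtrsim_Cr_0^2M^2|\cL|$. Since $|\cL|\geq\rho^{\epsilon-\tau}$, the second bound follows.
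\end{proof}

\subsection{Jets}
We use the closed convex cone
\[ \cA:=\{(a,\bc)\in\R\times\R^k:0\leq c_j-c_{j+1}\leq a\text{ for }0\leq j\leq k-2\}. \]
Its coordinates are indexed by $*,0,\ldots,k-1$. We denote the corresponding unit vectors and derivatives by $e_*,e_j$ and $\partial_*,\partial_j$.

\begin{lemma}\label{l:stable}
Let $(a,\bc)\in\cA$, and let $u=f-g$, where $f,g$ belong to a $k$-transversal family on $[0,1]$. Suppose that $|u^{(j)}(y)|\lesssim\delta^{c_j}$ for all $j<k$. Then $\|u\|\lesssim\delta^{c_{k-1}}$, and $|u^{(j)}(y')|\lesssim\delta^{c_j}$ for all $j<k$ whenever $|y'-y|\leq\delta^a$.
\end{lemma}

\begin{proof}
The first claim is \eqref{e:trans}, since $c_{k-1}=\min_jc_j$. It implies the second for $j=k-1$. The other cases follow by downward induction, using the mean value theorem and $a+c_{j+1}\geq c_j$.
\end{proof}

\subsection{Uniform sets}
\begin{lemma}\label{l:uniform}
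Let $\pi_1,\ldots,\pi_N$ be maps on a finite set $\Omega$ with $|\Omega|\geq2$, and let $K=(2\log_2|\Omega|)^N$. There is $\Omega'\subset\Omega$ with $|\Omega'|\geq|\Omega|/(2K)$ such that, for each $i$, the sizes of the non-empty fibres of $\pi_i|_{\Omega'}$ agree up to a factor $4NK$.
\end{lemma}

\begin{proof}
Pigeonholing gives numbers $m_i$ and at least $|\Omega|/K$ elements whose $\pi_i$-fibres in $\Omega$ have size in $[m_i,2m_i)$ for every $i$. For each $i$, at most $|\Omega|/m_i$ fibres are involved. Starting from these elements, repeatedly delete any $\pi_i$-fibre with fewer than $m_i/(2NK)$ remaining elements. At most $|\Omega|/(2K)$ elements are deleted.
\end{proof}

\section{The branching function}\label{s:branching}

The rest of the paper proves Theorem \ref{t:discrete} by contradiction. Fix the parameters and one of the cases (i)--(iii), with its exponent $p$. Suppose that there is a sequence of counterexamples along which $\delta\to0$ and $\epsilon\to0$. We suppress the index, and $o(1)$ refers to this sequence. In case (iii) we may assume that the same alternative holds throughout.

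\subsection{Passing to a limit}
By dyadic pigeonholing, and increasing $M$, we may assume that $M\leq|E_f|\leq2M$ for all $f\in\cF$. Let $\Omega=\{(x,f):f\in\cF,\ x\in E_f\}$, so that $|\Omega|\lesssim\delta^{-k-1}$. Write
\[ x_a:=\lfloor x\rfloor_a,\qquad J_\bc(y):=\big(\lfloor f^{(j)}(y)\rfloor_{c_j}\big)_{0\leq j<k}. \]
Note that $x_1=x$. Consider all finite tuples formed from the maps $f$, $x_a$ and $J_\bc(x_a)$, with $a\geq0$ and $\bc$ rational. There are countably many. Apply Lemma \ref{l:uniform} to the first $N$ tuples, where $N\to\infty$ so slowly that $NK=\delta^{-o(1)}$.

Let $(x,f)$ be uniformly distributed on the resulting set $\Omega'$. Along a subsequence, the Shannon entropy of each tuple $\pi$, divided by $\log(1/\delta)$, converges to a limit $\HH(\pi)$. Conditional entropies are normalised in the same way. By uniformity, for any two tuples $\pi,\pi'$,
\begin{equation}\label{e:count}
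\text{each value of $\pi$ on $\Omega'$ occurs with $\delta^{-\HH(\pi'\mid\pi)+o(1)}$ values of $\pi'$.}
\end{equation}
For rational $(a,\bc)\in\cA$, define
\[ G(a,\bc):=\HH(J_\bc(x_a)\mid x_a),\qquad\sigma(a):=\HH(x_a\mid f). \]
The function $\sigma$ extends to a non-decreasing $1$-Lipschitz function with $\sigma(0)=0$. Every $f$ which occurs in $\Omega'$ does so with $\delta^{o(1)}M$ values of $x$. Hence the non-concentration of $E_f$ gives
\begin{equation}\label{e:sigma}
\sigma(a)\geq sa,\qquad a\in[0,1].
\end{equation}

\begin{lemma}\label{l:G}
The function $G$ extends to a Lipschitz function on $\cA$. In the interior of $\cA$, the following hold in the sense of distributions, for $0\leq j<k$:
\begin{enumerate}
\item[(a)] $0\leq\partial_jG\leq1$, and $\partial_jG=0$ where $c_j<0$ or $c_{k-1}>1$;
\item[(b)] $\partial_i\partial_jG\leq0$ for all $i\in\{*,0,\ldots,k-1\}\setminus\{j\}$.
\end{enumerate}
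\end{lemma}

\begin{proof}
Let $(a,\bc)\in\cA$ and $a'\geq a$. By Lemma \ref{l:stable}, once $x_{a'}$ is given, each of $J_\bc(x_a)$ and $J_\bc(x_{a'})$ determines the other up to $O(1)$ possibilities. Thus
\begin{equation}\label{e:move}
G(a',\bc)=\HH(J_\bc(x_a)\mid x_{a'}),
\end{equation}
and in particular $0\leq G(a,\bc)-G(a',\bc)\leq a'-a$. For $h>0$,
\[ G(a,\bc+he_j)-G(a,\bc)=\HH(\lfloor f^{(j)}(x_a)\rfloor_{c_j+h}\mid J_\bc(x_a),x_a)\in[0,h]. \]
Increasing $c_i$ with $i\neq j$ adds to the conditioning on the right. By \eqref{e:move}, so does increasing $a$. This proves (b). If $c_j\leq0$, the $j$th coordinate of $J_\bc$ takes $O(1)$ values. If $c_{k-1}\geq1$, then $x_a$ and $J_\bc(x_a)$ determine $f$ up to $O(1)$ possibilities, because $\cF$ is $\delta$-separated. This completes (a).
\end{proof}

We restrict $G$ to a two-dimensional subset of $\cA$. For $(c,a)\in S:=\R\times[0,1]$, let
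\[ \iota(c,a):=(a;c,c-a,\ldots,c-(k-1)a),\qquad\phi:=G\circ\iota,\qquad\beta(c):=\phi(c,0). \]
Then $\phi(c,a)=0$ for $c\leq0$, and $\phi(c,a)=\HH(f\mid x_a)$ for $c\geq k$. Functions with the same value of $J_{(c,\ldots,c)}(0)$ form a set of diameter $\lesssim\delta^c$. Hence the non-concentration of $\cF$ gives
\begin{equation}\label{e:beta}
\beta(c)\geq tc,\qquad c\in[0,1].
\end{equation}
In case (iii), equality holds either throughout \eqref{e:sigma} or throughout \eqref{e:beta}.

Finally, $\phi(1,1)=\HH(\lfloor f(x)\rfloor_1\mid x)$, and
\[ \HH(x,\lfloor f(x)\rfloor_1)=\HH(x\mid f)+[\HH(f)-\HH(f\mid x)]+\phi(1,1). \]
Since $M=\delta^{-\HH(x\mid f)+o(1)}$, the failure of \eqref{e:discrete} implies
\begin{equation}\label{e:counter}
\phi(1,1)+\phi(k,0)-\phi(k,1)<p.
\end{equation}

\subsection{Densities}
The set $\iota(S)$ is null in $\cA$, so Rademacher's theorem does not give derivatives of $G$ there. We obtain them from Lemma \ref{l:G}(b).

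\begin{proposition}\label{p:densities}
There are compactly supported Borel functions $d_0,\ldots,d_{k-1}\colon S\to[0,1]$ with $\partial_c\phi=\sum_jd_j$ a.e., and with the following properties.
\begin{enumerate}
\item[(a)] There are smooth functions $d_j^\varepsilon\geq0$, supported in a fixed compact subset of $S$, such that $d_j^\varepsilon\to d_j$ in $L^1(S)$ and $\sum_jd_j^\varepsilon(c,0)\,dc\to d\beta$ weakly as $\varepsilon\to0$, and
\[ \sum_{j\geq m}(\partial_a+j\partial_c)d_j^\varepsilon\leq0,\qquad0\leq m<k. \]
\item[(b)] There is a sequence $h\to0$ along which, for a.e.\ $(c,a)\in S$,
\begin{equation}\label{e:linear}
G(\iota(c,a)+hw')-G(\iota(c,a)+hw)=h\sum_jd_j(c,a)(w_j'-w_j)+o(h),
\end{equation}
uniformly for $w,w'$ in bounded subsets of $\cA$ with $w_*=w_*'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\chi_\varepsilon$ be a smooth probability density supported in $B(0,\varepsilon)\cap\operatorname{int}\cA$, and put $G^\varepsilon(z)=\int G(z+w)\chi_\varepsilon(w)\,dw$. Since $\cA$ is a convex cone, $G^\varepsilon$ is smooth on $\cA$ and inherits the inequalities of Lemma \ref{l:G}. For small $w\in\cA$, define
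\[ D_j^\varepsilon[w](c,a):=(\partial_jG^\varepsilon)(\iota(c,a)+w). \]
These functions take values in $[0,1]$ and are supported in a fixed compact subset of $S$. By the chain rule,
\[ (\partial_a+j\partial_c)D_j^\varepsilon[w]=\partial_*\partial_jG^\varepsilon+\sum_{i=0}^{k-1}(j-i)\partial_i\partial_jG^\varepsilon, \]
with the right side evaluated at $\iota(c,a)+w$. When we sum over $j\geq m$, the terms with $i\geq m$ cancel. Therefore
\begin{equation}\label{e:kinetic}
-\sum_{j\geq m}(\partial_a+j\partial_c)D_j^\varepsilon[w]=\sum_{j\geq m}|\partial_*\partial_jG^\varepsilon|+\sum_{0\leq i<m\leq j}(j-i)|\partial_i\partial_jG^\varepsilon|.
\end{equation}
The integral of the left side over $S$ is $O(1)$. Letting $m$ vary, we see that every mixed derivative $(\partial_i\partial_jG^\varepsilon)(\iota(\cdot)+w)$, $i\neq j$, has $L^1(S)$-norm $O(1)$, uniformly in $\varepsilon$ and $w$.

It follows that $w\mapsto D_j^\varepsilon[w]\in L^1(S)$ is $O(1)$-Lipschitz near $0$ on the convex set $\cA\cap\{w_j=0\}$. Subtracting $w_j(0;1,\ldots,1)$ from $w$ keeps it in $\cA$, and only translates $D_j^\varepsilon[w]$ in the variable $c$. Hence
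\[ w\mapsto D_j^\varepsilon[w](\cdot-w_j,\cdot)\in L^1(S) \]
is $O(1)$-Lipschitz near $0$ in $\cA$.

Let $D_j[w]=(\partial_jG)(\iota(\cdot)+w)$. By Fubini's theorem, $D_j^\varepsilon[w]\to D_j[w]$ in $L^1(S)$ for a.e.\ $w$, along a subsequence. So the Lipschitz estimate holds for $D_j[w](\cdot-w_j,\cdot)$ outside a null set of $w$, and this map has a limit $d_j$ at $w=0$. By continuity of translation in $L^1$,
\begin{equation}\label{e:trace}
\|D_j[w]-d_j\|_{L^1(S)}\to0\quad\text{as $w\to0$ in $\cA$, outside a null set.}
\end{equation}

Put $d_j^\varepsilon:=D_j^\varepsilon[0]=\int D_j[w]\chi_\varepsilon(w)\,dw$. Then $\sum_jd_j^\varepsilon=\partial_c(G^\varepsilon\circ\iota)$, and $G^\varepsilon\circ\iota\to\phi$ uniformly. Together with \eqref{e:kinetic} and \eqref{e:trace}, this proves (a) and $\partial_c\phi=\sum_jd_j$.

By \eqref{e:trace} and Fubini's theorem, there is a sequence $h\to0$ along which, for a.e.\ $(c,a)$, the function $w\mapsto(\partial_jG)(\iota(c,a)+hw)$ converges to the constant $d_j(c,a)$ in $L^1_{\mathrm{loc}}(\cA)$. The functions
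\[ w\mapsto h^{-1}[G(\iota(c,a)+hw)-G(\iota(c,a))] \]
are uniformly Lipschitz. Each of their locally uniform limits therefore equals $\sum_jd_j(c,a)w_j$ plus a function of $w_*$. This proves (b).
\end{proof}

\section{Local estimates}\label{s:local}

\begin{proposition}\label{p:local}
For a.e.\ $(c,a)\in S$ with $\sigma'(a)>0$, the following hold at $(c,a)$ for every $0\leq j\leq k-2$ with $d_{j+1}>0$.
\begin{enumerate}
\item[(a)] $d_j\geq\max\{d_{j+1},\sigma'(a)\}$.
\item[(b)] If $j\leq k-3$, or if the families $\cF$ are strongly transversal with constant $O(\mathfrak T)$, then $d_j\geq\min\{1,d_{j+1}+\sigma'(a)\}$.
\end{enumerate}
In particular, (b) is always available for $j=0$.
\end{proposition}

\begin{proof}
Fix $(c,a)$ with $0<a<1$ at which \eqref{e:linear} holds and $\varsigma:=\sigma'(a)>0$. Fix $j$ with $d_{j+1}>0$, and put $\tau:=d_j+d_{j+1}$. Let $\varepsilon\in1/\N$ be small. Below, $r$ ranges over $\{0,\varepsilon,2\varepsilon,\ldots,1\}$.

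\medskip\noindent\textbf{Step 1: Choosing scales.}
Define $w\in\cA$ by $w_*=2$, $w_{k-1}=0$, $w_j-w_{j+1}=2$, and $w_i-w_{i+1}=1$ for $i\neq j$. The points
\[ w+r(e_j+e_{j+1}),\qquad w+e_*,\qquad w+e_*+e_j,\qquad w+e_*+e_j+e_{j+1} \]
all lie in $\cA$. Choose $h<\min\{\alpha a,(1-a)/3\}$ such that the errors in \eqref{e:linear} at these points are at most $\varepsilon h$. Require the same of the error in the first order expansion of $\sigma$ on $[a,a+3h]$. By continuity we may replace $c,a,h$ by nearby rationals, keeping the numbers $d_i$ and $\varsigma$, at the cost of doubling the errors.

Write $(a_0,\bc)=\iota(c,a)+hw$. Then $c_j-c_{j+1}=a_0$, and the other consecutive differences equal $a_0-h$. Consider the tuples
\begin{gather*}
L_r:=(x_{a_0},J_{\bc+rh(e_j+e_{j+1})}(x_{a_0})),\qquad Q:=L_0,\\
y:=x_{a_0+h},\qquad Z:=(Q,y,J_{\bc+he_j}(y)).
\end{gather*}
We claim that
\begin{align}
\HH(L_r\mid Q)&=\tau rh+O(\varepsilon h),\label{e:E1}\\
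\HH(x_{a_0+rh}\mid L_1)&\geq\varsigma rh-O(\varepsilon h),\label{e:E2}\\
\HH(Z\mid Q)&\leq\HH(y\mid L_1)+d_jh+O(\varepsilon h).\label{e:E3}
\end{align}
The first is \eqref{e:linear}. For the second, $L_1$ is a function of $(x_{a_0},f)$, so the left side is at least $\sigma(a_0+rh)-\sigma(a_0)$. For the third, \eqref{e:move} and \eqref{e:linear} give
\[ \HH(Z\mid Q,y)=d_jh+O(\varepsilon h),\qquad\HH(L_1\mid Q,y)=\tau h+O(\varepsilon h). \]
By symmetry of mutual information,
\[ \HH(y\mid Q)-\HH(y\mid L_1)=\HH(L_1\mid Q)-\HH(L_1\mid Q,y)=O(\varepsilon h). \]
Now \eqref{e:E3} follows from $\HH(Z\mid Q)=\HH(y\mid Q)+\HH(Z\mid Q,y)$.

\medskip\noindent\textbf{Step 2: A planar configuration.}
Take a configuration far along the sequence, and fix a value of $Q$. This fixes $y_0:=x_{a_0}$. Let $f_0$ be a function occurring with this value. For every such function $f$, define
\[ U_f(\xi):=\delta^{-c_j}(f-f_0)^{(j)}(y_0+\delta^{a_0}\xi),\quad\xi\in[0,1],\qquad\lambda_f:=(U_f(0),U_f'(0)). \]
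Put $\rho:=\delta^{a_0+h}/\delta^{a_0}\sim\delta^h$. The points $\lambda_f$ are bounded, and $L_r$ records the position of $\lambda_f$ in a grid of mesh $\sim\rho^r$.

Choose one representative $f$ for each value of $L_1$. Retain a fixed proportion of them so that the points $\lambda_f$ are $\rho$-separated. By \eqref{e:count} and \eqref{e:E1}, these points form a $(\rho,\tau,\rho^{-O(\varepsilon)})$-set $\cL$.

For $\lambda\in\cL$, let $E_\lambda$ be the set of numbers $\xi=(y-y_0)/\delta^{a_0}$ occurring with the corresponding value of $L_1$. By \eqref{e:count} and \eqref{e:E2}, this is a $(\rho,\varsigma,\rho^{-O(\varepsilon)})$-set. Its cardinality is $\delta^{o(1)}M'$, where $M':=\delta^{-\HH(y\mid L_1)}$.

If $f$ and $g$ have the same value of $L_1$, then $|U_f-U_g|\lesssim\rho$ on $[0,1]$, by Lemma \ref{l:stable}. Moreover, $Z$ determines $\xi$, and it determines $U_f(\xi)$ up to $O(\rho)$. So \eqref{e:count} and \eqref{e:E3} give, with $f$ ranging over the representatives,
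\begin{equation}\label{e:upper}
|\{(\xi,U_f(\xi)):\lambda_f\in\cL,\ \xi\in E_{\lambda_f}\}|_\rho\leq\rho^{-d_j-O(\varepsilon)}M'.
\end{equation}

\medskip\noindent\textbf{Step 3: Proof of (b).}
If $j\leq k-3$, Lemma \ref{l:stable} gives
\[ |U_f''|\lesssim\delta^{2a_0-c_j+c_{j+2}}\sim\rho. \]
If $j=k-2$ and $\cF$ is strongly transversal, then
\[ |U_f'(\xi)-U_f'(0)|\lesssim\delta^{-c_{k-1}}\delta^{\alpha a_0}\|f-f_0\|\lesssim\delta^{\alpha a_0}\lesssim\rho. \]
In both cases $U_f$ is within $O(\rho)$ of the affine function with coefficients $\lambda_f$. Compare \eqref{e:upper} with Theorem \ref{t:RW}, and let $\varepsilon\to0$. We obtain
\[ d_j\geq\min\{\tau,(\varsigma+\tau)/2,1\}. \]
Since $\tau=d_j+d_{j+1}>d_j$, this is (b).

\medskip\noindent\textbf{Step 4: Proof of (a).}
As (b) implies (a), only $j=k-2$ remains. We verify \eqref{e:diam}. Let $f,g$ be representatives, and write
\[ u=f-g,\qquad\Delta=|\lambda_f-\lambda_g|,\qquad\mu=\delta^{-c_{k-1}}\|u\|. \]
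We may assume that $\Delta$ exceeds a large multiple of $\rho$, and that $|U_f-U_g|\leq\rho$ somewhere. Since $|U_f'-U_g'|\lesssim\mu$ everywhere, this forces $\mu\gtrsim\Delta$.

On $[y_0,y_0+\delta^{a_0}]$, Lemma \ref{l:stable} bounds all derivatives of $u$ of order at most $k-2$ by $O(\delta^{a_0+c_{k-1}})$. This is $o(\|u\|)$, because $a_0>h$. Hence \eqref{e:trans} gives $|u^{(k-1)}|\geq\|u\|/\mathfrak T$ on this interval. In other words $|U_f'-U_g'|\gtrsim\mu\gtrsim\Delta$ on $[0,1]$, and \eqref{e:diam} follows.

Lemma \ref{l:elementary} and \eqref{e:upper} now give $d_j\geq\min\{\varsigma,\tau\}$ and $d_j\geq\tau/2$, on letting $\varepsilon\to0$. This is (a).
\end{proof}

\section{A particle system}\label{s:particles}

From now on we only use \eqref{e:sigma}, \eqref{e:beta}, \eqref{e:counter} and the properties of the functions $d_j$. We call $c$ the \emph{position} and $a$ the \emph{time}.

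\subsection{Trajectories}
A \emph{particle} consists of a starting point $X_0\in\R$ and times
\[ 0=T_k\leq T_{k-1}\leq\cdots\leq T_0\leq1. \]
During $(T_{j+1},T_j)$ it has \emph{type} $j$ and speed $v(a)=j$. After $T_0$ it has no type and speed $0$, and we call it \emph{discarded}. Its position at time $a$ is $X(a)=X_0+\int_0^av$. The points $(X(T_j),T_j)$ are its \emph{corners}. Note that $v$ is non-increasing.

\begin{proposition}\label{p:particles}
There is a finite measure $\PP$ on particles such that $X_0$ has distribution $d\beta$, and such that for all $0\leq j<k$ and all bounded Borel functions $\zeta$ on $S$,
\begin{equation}\label{e:occupation}
\int\!\!\int_{T_{j+1}}^{T_j}\zeta(X(a),a)\,da\,d\PP=\int_S\zeta d_j.
\end{equation}
\end{proposition}

\begin{proof}
Put $n_j:=d_j^\varepsilon+\varepsilon e^{-(c-ja)^2}>0$ and $\mu_m:=-\sum_{j\geq m}(\partial_a+j\partial_c)n_j$, with $\mu_k=0$. By Proposition \ref{p:densities}(a), the functions $\mu_m$ are non-negative and compactly supported. They satisfy
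\[ (\partial_a+j\partial_c)n_j=\mu_{j+1}-\mu_j. \]

Consider the following Markov process. Particles start with type $j$ according to the density $n_j(c,0)$. A particle of type $j$ changes to type $j-1$, or is discarded if $j=0$, at rate $\mu_j/n_j$. Changes which have not occurred by time $1$ are assigned that time. The densities $m_j$ of the various types solve
\[ (\partial_a+j\partial_c)m_j=\frac{\mu_{j+1}}{n_{j+1}}m_{j+1}-\frac{\mu_j}{n_j}m_j,\qquad m_j(\cdot,0)=n_j(\cdot,0), \]
where the first term is absent for $j=k-1$. Solving along characteristics, from $j=k-1$ downwards, gives $m_j=n_j$. So the law $\PP^\varepsilon$ of the process satisfies \eqref{e:occupation} with $n_j$ in place of $d_j$.

The measures $\PP^\varepsilon$ are tight and have bounded mass. Let $\PP$ be a weak limit as $\varepsilon\to0$. For $\zeta\in C_c(S)$, the inner integral in \eqref{e:occupation} is a bounded continuous function of $(X_0,T_{k-1},\ldots,T_0)$. Thus \eqref{e:occupation} holds for such $\zeta$, and hence for all bounded Borel $\zeta$.
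\end{proof}

By \eqref{e:occupation}, for a.e.\ $a$ the positions of the type $j$ particles have density $d_j(\cdot,a)$. Changing variables to $y=X(a)-ia$ in \eqref{e:occupation} also gives the following, for $i\neq j$ and a.e.\ $y$:
\begin{equation}\label{e:crossing}
\begin{gathered}
\text{the times at which particles of type $j$ meet the line $c=y+ia$}\\
\text{are distributed with density $|i-j|\,d_j(y+ia,a)$.}
\end{gathered}
\end{equation}

Let $\nu$ be the distribution of the final position $X(1)$. For a.e.\ $a$, the discarded particles have mass $\phi(k,0)-\phi(k,a)$. The other particles with $X(a)<1$ have mass $\phi(1,a)$. Letting $a\to1$ and using \eqref{e:counter}, we get
\begin{equation}\label{e:nu}
\nu([0,1))<p.
\end{equation}

\subsection{Walls}
The measure $\nu$ need not have density at most $1$. We correct this by moving the excess to the right. Define
\[ \gamma(c):=\inf_{0\leq c'\leq c}\big[\nu([0,c'))+c-c'\big],\qquad c\in[0,1]. \]
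Let $g$ be the density of the absolutely continuous part of $\nu$.

\begin{lemma}\label{l:gamma}
The function $\gamma$ is $1$-Lipschitz, $\gamma(0)=0$ and $\gamma(1)<p$. For a.e.\ $(c,a)\in[0,1]^2$,
\begin{equation}\label{e:d0}
d_0(c,a)\leq\min\{g(c),1\}\leq\gamma'(c).
\end{equation}
If $b\in(0,1)$ and $\gamma'(b)<1$, then $\gamma(b)=\nu([0,b))$, and $\nu([c,b))\leq b-c$ for all $c\in[0,b]$.
\end{lemma}

\begin{proof}
Let $c_1<c_2$. Clearly $\gamma(c_2)\leq\gamma(c_1)+c_2-c_1$. Considering the cases $c'\leq c_1$ and $c'>c_1$ in the infimum gives
\[ \gamma(c_2)\geq\gamma(c_1)+\int_{c_1}^{c_2}\min\{g,1\}. \]
A particle of type $0$ is already at its final position, so $d_0\leq g$. With \eqref{e:nu}, this proves the first assertions.

Now let $\gamma'(b)<1$. For small $h>0$, the infimum over $c'\leq b-h$ in the definition of $\gamma(b)$ equals $\gamma(b-h)+h>\gamma(b)$. So the infimum is approached as $c'\to b$, and it equals $\nu([0,b))$. Comparing with $c'=c$ gives the last claim.
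\end{proof}

A line $c=y+ia$, with $i\in\{0,\ldots,k-1\}$, is \emph{good} if
\begin{itemize}
\item \eqref{e:crossing} holds on it for all $j\neq i$,
\item almost no particle has a corner on it,
\item Proposition \ref{p:local} and \eqref{e:d0} hold at almost all of its points where they apply.
\end{itemize}
For each $i$, almost every line is good. A particle is \emph{typical} if $X_0\geq 0$ and, for each $j\geq1$ with $T_{j+1}<T_j$, its type $j$ segment lies on a good line and $d_j>0$ a.e.\ on that segment. By \eqref{e:occupation}, almost every particle is typical.

A point $b\in(0,1)$ is a \emph{wall} if the line $c=b$ is good and $\gamma'(b)<1$. Thus $\gamma'=1$ at almost every point which is not a wall.

\begin{lemma}\label{l:rules}
\leavevmode
\begin{enumerate}
\item[(a)] Let $b$ be a wall and $j\geq1$. For a.e.\ $a$ we have $d_j(b,a)\leq1-\sigma'(a)$. For a.e.\ $a$ with $\sigma'(a)>0$ we have $d_j(b,a)\leq(\gamma'(b)-\sigma'(a))_+$, and in case (iii) also $d_j(b,a)\leq(\gamma'(b)-j\sigma'(a))_+$.
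\item[(b)] Along a typical particle, $d_0\geq\sigma'$ at almost all times with $v\geq1$, and $d_1\geq\sigma'$ at almost all times with $v\geq2$. Consequently, if $a_1<a_2$ and $X(a_2)\leq1$, then
\begin{equation}\label{e:cover}
\gamma(X(a_2))-\gamma(X(a_1))\geq\int_{a_1}^{a_2}v\,d\sigma.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
There is nothing to prove at times with $\sigma'(a)=0$. At the other times, Proposition \ref{p:local}(a) gives $d_0\geq d_1\geq\cdots\geq d_{k-1}$. On a wall we have $d_0\leq\gamma'(b)<1$. So (a) follows from Proposition \ref{p:local}(b), applied to the pair $(d_0,d_1)$, or to all consecutive pairs in case (iii).

The first part of (b) follows from Proposition \ref{p:local}(a). Then \eqref{e:cover} follows from \eqref{e:d0} and the chain rule.
\end{proof}

We will repeatedly use the following consequence of \eqref{e:sigma}. If $V\geq0$ is non-increasing on $[0,a]\subset[0,1]$, then
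\begin{equation}\label{e:abel}
\int_0^aV\,d\sigma\geq s\int_0^aV.
\end{equation}
Indeed, the superlevel sets of $V$ are intervals starting at $0$.

\subsection{Fast particles}
The next lemma is the source of \eqref{e:main2}.

\begin{lemma}\label{l:fast}
Let $s\geq3/4$, and let $b$ be a wall. Then $d_j(b,a)=0$ for all $j\geq2$ and a.e.\ $a$.
\end{lemma}

\begin{proof}
Let $\omega$ be a typical particle, with starting point $X_0$ and speed $v$, which meets $b$ at time $a$ with type at least $2$. Put $\ell:=b-X_0=\int_0^av$. Then $2a\leq\ell<1$.

Consider the particles which $\omega$ meets during $(0,a)$ and which have type $0$ or $1$ at the meeting. Afterwards they stay behind $\omega$ until time $a$, so none is counted twice. By \eqref{e:crossing} and Lemma \ref{l:rules}(b), their mass is at least
\[ \int_0^av\,d\sigma+\int_0^a(v-1)\,d\sigma=\sigma(a)+2\int_0^a(v-1)\,d\sigma. \]

Almost every one of them either has final position in $[X_0,b)$, or meets $b$ with type $1$. In the second case the meeting occurs during $[a,\ell]$, because such a particle is behind $\omega$ but ahead of the line of speed $1$ starting from $X_0$. By Lemma \ref{l:gamma}, the first alternative accounts for mass at most $\ell$. By \eqref{e:crossing} and Lemma \ref{l:rules}(a), the second accounts for mass at most $\ell-a-\sigma(\ell)+\sigma(a)$. Hence
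\[ 2\int_0^a(v-1)\,d\sigma+\sigma(\ell)\leq2\ell-a. \]
Applying \eqref{e:abel} to $v-2$ gives $\int_0^a(v-1)\,d\sigma\geq\sigma(a)+s(\ell-2a)$. Together with $\sigma(\ell)\geq s\ell$ and $s\geq3/4$, we obtain
\[ 2(\sigma(a)-sa)\leq2\ell-a-s(3\ell-2a)\leq\frac a2-\frac\ell4\leq0. \]

So, by \eqref{e:crossing}, for $j\geq2$ the function $d_j(b,\cdot)$ vanishes a.e.\ outside $\{a:\sigma(a)=sa\}$. On this set $\sigma'=s$ a.e. At such a time, $d_j(b,a)>0$ would give $d_1(b,a)\geq s$ by Proposition \ref{p:local}(a), whereas $d_1(b,a)\leq1-s$ by Lemma \ref{l:rules}(a). This is impossible.
\end{proof}

\section{General case}\label{s:general}

We first make a choice which applies in all three cases. Since $\gamma(1)<p$, the smallest minimiser $\bar c$ of $\gamma(c)-pc$ on $[0,1]$ is positive, and
\begin{equation}\label{e:minimiser}
\gamma(\bar c)-\gamma(c)<p(\bar c-c),\qquad0\leq c<\bar c.
\end{equation}
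As $p\leq1$, every left neighbourhood of $\bar c$ contains a positive measure set of walls $b$ with $\gamma'(b)<p$. In particular $\gamma(\bar c)=\nu([0,\bar c))$, by Lemma \ref{l:gamma} and left continuity.

For the rest of this section we are in case (i) or (ii). Put $\kappa:=k-1$ in case (i), and $\kappa:=1$ in case (ii). Then $p=p_{\kappa+1}(s,t)$. By Lemma \ref{l:fast} in case (ii), and trivially in case (i), almost no particle meets a given wall with type exceeding $\kappa$.

Call a particle a \emph{survivor} if $X_0<\bar c\leq X(1)$. Let $\theta$ be the density of the starting points of survivors. Then
\begin{equation}\label{e:balance}
t\bar c\leq\beta(\bar c)=\gamma(\bar c)+\int\theta<p\bar c+\int\theta.
\end{equation}
Since $p\leq t$, we have $\int\theta>0$. Let $\sB\subset[0,\bar c]$ be the support of $\theta\,dc$. Let $\sW$ be the closure of the set of walls in $(0,\bar c)$, so that $\bar c\in\sW$.

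Every point of $\sB$ is a limit of starting points of typical survivors. So \eqref{e:cover} and \eqref{e:abel} give
\begin{equation}\label{e:kaufman}
\gamma(w)-\gamma(u)\geq s(w-u),\qquad u\in\sB,\ u\leq w\leq\bar c.
\end{equation}

\subsection{Two estimates for survivors}

\begin{lemma}\label{l:block}
Let $u\in\sB$, $b\in\sW$ and $u\leq b\leq w\leq\bar c$. Then
\[ \int_u^b\theta\leq\kappa\big[(b-u)+\gamma(w)-\gamma(b)-s(w-u)\big]. \]
\end{lemma}

\begin{proof}
Denote the bracket by $R$. Since $\gamma$ is $1$-Lipschitz, \eqref{e:kaufman} gives $R\geq0$. This settles the case $b=u$. By continuity we may therefore assume that $b>u$ is a wall.

Almost every survivor starting in $[u,b)$ meets $b$ with some type $j\in\{1,\ldots,\kappa\}$. Let $\Theta_j$ be the mass of those which do so with type $j$. It suffices to show that $\Theta_j\leq R$. Assume that $\Theta_j>0$, and let $a_j$ be the essential supremum of the meeting times. By \eqref{e:crossing} and Lemma \ref{l:rules}(a),
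\begin{equation}\label{e:flux}
\Theta_j\leq ja_j-j\sigma(a_j).
\end{equation}

Take one of these survivors which is typical. Let $a$ be the time at which it meets $b$, and $a'\leq1$ the time at which it reaches $w$. Its speed before time $a$ is at least $j$, so $ja\leq b-u$. Let $V$ equal $j$ on $[0,a]$, and equal the speed of the particle on $(a,a']$. Then $V$ is non-increasing, so \eqref{e:cover} and \eqref{e:abel} give
\[ j\sigma(a)+\gamma(w)-\gamma(b)\geq\int_0^{a'}V\,d\sigma\geq s(ja+w-b). \]
Let $a\to a_j$ along such survivors, and insert the result in \eqref{e:flux}. Since $ja_j\leq b-u$, we get
\[ \Theta_j\leq(1-s)ja_j+\gamma(w)-\gamma(b)-s(w-b)\leq R.\qedhere \]
\end{proof}

\begin{lemma}\label{l:pointwise}
We have $\theta\leq\kappa(\gamma'-s)$ a.e.\ on $\sB\cap\sW$.
\end{lemma}

\begin{proof}
By \eqref{e:sigma}, the set $\{\sigma'\geq s\}$ has positive measure in every neighbourhood of $0$. Choose times $a_l\to0$ in this set which avoid the null sets in the statements above.

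A survivor which is to the left of $\bar c$ is still moving. So, on $(0,\bar c)$, the positions of survivors at time $a_l$ have density at most $\sum_{j\geq1}d_j(\cdot,a_l)$. By Lemma \ref{l:rules}(a) and the choice of $\kappa$, this is at most $\kappa(\gamma'-s)_+$ at almost every wall, and it is at most $k$ elsewhere. These bounds do not depend on $l$, and the distributions converge weakly to $\theta\,dc$. Hence $\theta\leq\kappa(\gamma'-s)_+$ at almost every wall in $(0,\bar c)$. By \eqref{e:kaufman}, $\gamma'\geq s$ a.e.\ on $\sB$. This proves the lemma at walls.

At almost all other points $\gamma'=1$. Lemma \ref{l:block} with $w=b$ gives $\int_u^b\theta\leq\kappa(1-s)(b-u)$ for all $u<b$ in $\sB\cap\sW$. Thus $\theta\leq\kappa(1-s)$ at every Lebesgue point of $\theta$ which is a non-isolated point of $\sB\cap\sW$.
\end{proof}

\subsection{Proof of Theorem \ref{t:discrete}(i)--(ii)}
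Let $u_0:=\min\sB<\bar c$. We claim that
\begin{equation}\label{e:global}
\int_{u_0}^{\bar c}\theta\leq\kappa\int_{u_0}^{\bar c}(\gamma'-s).
\end{equation}

Call a component $(c',c'')$ of $[u_0,\bar c]\setminus(\sB\cup\sW)$ a \emph{transition} if $c'\in\sW$ and $c''\in\sB$. Let $Y$ consist of $u_0$, $\bar c$, the set $\sB\cap\sW$, and the right endpoints of all transitions. Any accumulation point of these endpoints lies in $\sB\cap\sW$. So $Y$ is closed, and it differs from $\sB\cap\sW$ by a countable set. By Lemma \ref{l:pointwise}, it remains to prove
\begin{equation}\label{e:component}
\int_u^w\theta\leq\kappa[\gamma(w)-\gamma(u)-s(w-u)]
\end{equation}
for each component $(u,w)$ of $[u_0,\bar c]\setminus Y$.

Note that $u\in\sB$. Moreover, inside $(u,w)$ no point of $\sW$ precedes a point of $\sB$. Otherwise, between the two there would be a point of $\sB\cap\sW$ or a transition, and hence a point of $Y$.

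Suppose first that $\sW$ meets $(u,w]$, and put $b:=\inf(\sW\cap(u,w])\in\sW$. Then $\gamma'=1$ a.e.\ on $(u,b)$, and $\theta=0$ a.e.\ on $(b,w)$. So Lemma \ref{l:block} is exactly \eqref{e:component}.

Suppose next that $\sW$ does not meet $(u,w]$. Then $w$ is the right endpoint of a transition $(c',w)$ with $c'\leq u$. So $\theta=0$ a.e.\ on $(u,w)$, and \eqref{e:component} follows from \eqref{e:kaufman}. This proves \eqref{e:global}.

By \eqref{e:global} and \eqref{e:minimiser},
\[ 0<\int\theta\leq\kappa(p-s)(\bar c-u_0). \]
In particular $p>s$, and so $\int\theta\leq\kappa(p-s)\bar c$. Now \eqref{e:balance} yields $t<p+\kappa(p-s)$, that is,
\[ p>\frac{t+\kappa s}{\kappa+1}. \]
This contradicts $p=p_{\kappa+1}(s,t)$, and completes the proof of cases (i) and (ii). \qed

\section{Regular case}\label{s:regular}

We finally prove Theorem \ref{t:discrete}(iii), where $p=q_k(s,t)$. The function
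\[ \Psi(r):=\sum_{j=0}^{k-1}(r-js)_+=\max_{0\leq j\leq k}\Big(jr-\binom j2s\Big),\qquad r\geq0, \]
is strictly increasing, and $\Psi(p)\leq t$ by the definition of $q_k$.

Assume first that $\sigma(a)=sa$ on $[0,1]$. By \eqref{e:minimiser} and the sentence following it, there is a wall $b$ close to $\bar c$ with $\gamma'(b)<p$ and $\gamma(b)<pb$. A particle meeting $b$ with type $j\geq1$ does so by time $b/j$. By \eqref{e:crossing} and Lemma \ref{l:rules}(a), such particles have mass at most $b(p-js)_+$. The particles which stop before $b$ have mass $\gamma(b)$, by Lemma \ref{l:gamma}. Therefore
\[ tb\leq\beta(b)\leq\gamma(b)+b\sum_{j=1}^{k-1}(p-js)_+<b\Psi(p)\leq tb, \]
which is a contradiction.

Assume next that $\beta(c)=tc$ on $[0,1]$. Choose times $a_l\to0$ as in the proof of Lemma \ref{l:pointwise}. The distribution of $X(a_l)$ is at most $\nu+\sum_{j\geq1}d_j(c,a_l)\,dc$. By Lemma \ref{l:rules}(a), the sum is at most $\sum_{j\geq1}(\gamma'(c)-js)_+$ at almost every wall, and it is at most $k$ elsewhere. Let $l\to\infty$ and compare absolutely continuous parts. At almost every wall we obtain
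\[ t=\beta'\leq g+\sum_{j=1}^{k-1}(\gamma'-js)_+\leq\Psi(\gamma'), \]
where $g\leq\gamma'$ follows from \eqref{e:d0} and $\gamma'<1$. But $\gamma'<p$ on a positive measure set of walls, and there $\Psi(\gamma')<t$. This contradiction completes the proof of Theorem \ref{t:discrete}. \qed

\end{document}
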